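\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,bm,tikz}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\theoremstyle{definition}
\newtheorem{problem}{Problem}[section]
\numberwithin{equation}{section}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}{\varepsilon}
\newcommand{\tw}{\theta_{\rm w}}
\newcommand{\bv}{\mathbf v}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\Lin}{\mathcal L^{\rm in}}
\newcommand{\Lout}{\mathcal L^{\rm out}}
\newcommand{\Gs}{\Gamma_{\rm stem}}
\newcommand{\Gr}{\Gamma_{\rm refl}}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Global Mach Reflection]{Global Mach Reflection by a Thin Wedge\\ for the Pressure Gradient System}
\author{Claude}
\date{Autonomous unpublished manuscript}

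\begin{abstract}
We study the reflection of a plane shock by a wedge for the pressure gradient system, in a regime where regular reflection is impossible. Let $\tw$ be the wedge angle, and let $p_0<p_1$ be the pressures ahead of and behind the incident shock. We prove that, if $\tw$ is small and $p_0/p_1\le c\,\tw$, there is a global self-similar entropy solution with the Mach reflection pattern. The incident shock, a Mach stem and a reflected shock meet at a triple point, all with positive strength, and the flow behind the last two shocks is strictly subsonic. We find the position and strength of the reflected shock to leading order. We also prove that no such configuration exists when $\tw$ is small and $p_0/p_1\ge C\tw$. This locates, up to a constant factor, the onset of the von Neumann paradox for thin wedges. The same construction solves a two-dimensional Riemann problem with two converging shocks and two vortex sheets.
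\end{abstract}
\maketitle

\section{Introduction}

The flux in the two-dimensional (2-D) Euler equations
\[
\varrho_t+\dv(\varrho\bm u)=0,\quad
(\varrho\bm u)_t+\dv(\varrho\bm u\otimes\bm u)+\nabla p=0,\quad
(\varrho E)_t+\dv(\varrho E\bm u+p\bm u)=0
\]
has a convective part and a pressure part. Keeping only the latter and normalizing, one obtains the pressure gradient system
\begin{equation}\label{pgs}
\bm u_t+\nabla p=0,\qquad E_t+\dv(p\bm u)=0,\qquad E=\tfrac12|\bm u|^2+p .
\end{equation}
It also models slow flows with a large adiabatic exponent; see \cite{Zheng06,CWZ}.

The shock reflection problem is posed in the sector $\{\tw<\theta<\pi\}$, where $\theta$ is the polar angle of ${\rm x}=(x_1,x_2)$. The normal velocity vanishes on both walls, and
\begin{equation}\label{data}
(\bm u,p)|_{t=0}=\begin{cases}(\bm 0,p_0)&\text{for }x_1>0,\\ (\bm u_1,p_1)&\text{for }x_1<0,\end{cases}
\qquad \bm u_1=\Big(\frac{p_1-p_0}{h},0\Big),\quad h=\sqrt{\frac{p_0+p_1}2},
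\end{equation}
with $0\le p_0<p_1$. Far from the wedge, states $(0)$ and $(1)$ are separated by the incident shock $x_1=ht$.

Two basic patterns have been known since the work of Mach and von Neumann; see \cite{vN,BenDor}. In a regular reflection, the incident and reflected shocks meet on the wedge. Global regular reflections were constructed for \eqref{pgs} by Zheng \cite{Zheng06} for steep wedges, and for potential flow by Chen-Feldman \cite{CF10,CF18} up to the detachment angle. The four-shock Riemann problem for potential flow was solved in the same regime by Chen-Cliffe-Huang-Liu-Wang \cite{CCHLW}. For \eqref{pgs}, Zheng \cite{Zheng03} and Chen-Wang-Zhu \cite{CWZ} treated the Riemann problem with two vortex sheets and two \emph{diverging} shocks, which are joined by one diffracted shock. None of these solutions has a triple point.

In a Mach reflection, the two shocks meet at a triple point $T$ away from the wedge, and a third shock, the Mach stem, joins $T$ to the wedge; see Fig.~\ref{fig}. Much less has been proved for this pattern. Shuxing Chen \cite{SXC06,SXC08} studied the local structure near $T$ for the steady and self-similar Euler equations, and Chen-Deng-You \cite{CDY} recently proved a local stability theorem for steady flow in a truncated domain. The closest global result is that of \v{C}ani\'c-Keyfitz-Kim \cite{CKK} for the nonlinear wave system. They constructed a Mach stem, but modeled the reflected wave by a continuous function that is not a weak solution across the sonic line. For weak shocks, the jump conditions do not allow the triple point that appears to be observed. This is the von Neumann paradox, and computations show supersonic patches near $T$ in that regime \cite{TH,TSK,VEB}. To our knowledge, no global self-similar Mach reflection by a wedge has been constructed for the Euler equations or for any of their standard simplified models.

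\begin{figure}[ht]
\begin{tikzpicture}[scale=2.6]
\fill[gray!25] (0,0)--(1.35,0.166)--(1.35,0)--cycle;
\draw (-1.35,0)--(0,0)--(1.35,0.166);
\draw[thick] (0.707,0.707) arc (45:180:1);
\draw[thick] (0.707,0.707)--(0.707,1.2);
\draw[thick] (0.707,0.707) to[out=-90,in=97] (0.755,0.093);
\node[right] at (0.707,0.72) {$T$};
\node[right] at (0.707,1.12) {\small incident shock};
\node[right] at (0.73,0.38) {$\Gs$};
\node at (-0.55,1.0) {$\Gr$};
\node at (-0.1,0.45) {$\Omega$};
\node at (-1.2,0.65) {$(1)$};
\node at (1.25,0.7) {$(0)$};
\node[below] at (0,0) {$O$};
\end{tikzpicture}
\caption{Mach reflection in the self-similar plane}\label{fig}
\end{figure}

In this paper we construct such solutions for \eqref{pgs}, for all small $\tw$ and $p_0/p_1\le c_0\tw$. We also show that the order of this range is optimal: for small $\tw$ and $p_0/p_1\ge C_1\tw$, there is no Mach configuration with subsonic flow behind the stem and the reflected shock. In the range of existence, we also solve the Riemann problem of \cite{Zheng03,CWZ} for \emph{converging} shocks.

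The vorticity is stationary for \eqref{pgs}, so no slip line issues from $T$. For the Euler equations a slip line is unavoidable (see \cite{Elling}), and our theorems do not cover that case. We do not address uniqueness, the range between $c_0\tw$ and $C_1\tw$, or solutions with supersonic patches.

Our approximate solution follows two formal ideas of Lighthill: linearization in the wedge angle \cite{L1}, and the use of strained coordinates to fit a weak shock near a sonic circle \cite{L2}. We also use Alinhac's good unknown \cite{Alinhac} and the logarithmic cut-offs familiar from gluing constructions \cite{DK}.

In \S\ref{s2} we classify the triple points, formulate a free boundary problem, and state the main theorems. We solve this problem in \S\ref{s3} and prove the non-existence theorem in \S\ref{s4}. In \S\ref{s5} we recover the velocity and obtain the global solutions of \eqref{pgs}.

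\section{Reformulation of the Reflection Problem and Main Theorems}\label{s2}

By scaling, we take $p_1=1$ from now on. We seek solutions depending on $(\xi,\eta)={\rm x}/t=r(\cos\theta,\sin\theta)$, and use $\tau=1/r$ as the radial variable. Let $U$ and $V$ be the radial and angular components of $\bm u$. For smooth solutions with $p>0$, system \eqref{pgs} becomes
\begin{equation}\label{ss}
U_\tau=\tau p_\tau,\qquad V_\tau=-p_\theta,\qquad V_\theta+U=a\,p_\tau,\qquad\text{where } a:=\tau^2-\frac1p .
\end{equation}
Eliminating the velocity gives
\begin{equation}\label{pde}
\cN p:=a\,p_{\tau\tau}+\tau p_\tau+\frac{p_\tau^2}{p^2}+p_{\theta\theta}=0 .
\end{equation}
This equation is elliptic where the flow is subsonic, that is, where $p>r^2$.

\subsection{Shock waves and triple points in the self-similar coordinates}
Consider a shock $\tau=S(\theta)$ with a constant state of pressure $p_-$ on the side $\tau<S$. Let $[\,\cdot\,]$ denote the value behind the shock minus the value ahead, and let a prime denote $\dd/\dd\theta$ along the shock. The Rankine-Hugoniot conditions are
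\begin{gather}
[U]=[p]\,S,\qquad [V]=[p]\,S',\label{rhu}\\
(S^2+S'^2)(p+p_-)=2,\label{H}
\end{gather}
and the entropy condition is $p>p_-$. The incident shock is $\tau=S_I(\theta):=h^{-1}\cos\theta$. Differentiating \eqref{H}, we have
\begin{equation}\label{Hd}
p'=-(p+p_-)^2S'\kappa,\qquad \kappa:=S''+S .
\end{equation}
Define
\[
\cF p:=a\,p_\tau-S'p_\theta,\qquad b:=(p+p_-)^2\tau^2-p-3p_- .
\]
By \eqref{H}, $b=[p]-(p+p_-)^2S'^2$. Since $V_\theta+U=0$ for a constant state, \eqref{rhu}, \eqref{Hd} and $V_\tau=-p_\theta$ give $V_\theta+U-ap_\tau=b\kappa-\cF p$ behind the shock. Hence the third equation of \eqref{ss} holds on the shock if and only if
\begin{equation}\label{F}
\cF p=b\kappa .
\end{equation}
Eliminating $\kappa$ from \eqref{Hd} and \eqref{F} yields the derivative boundary condition of \cite{Zheng03,CWZ}.

Let $m_I,m_M,m_R$ be the slopes $S'$ of the incident shock, the stem and the reflected shock at a triple point, and let $p$ be the pressure behind it. By \eqref{rhu}, $U$ has the same value behind the stem and the reflected shock. The same is true of $V$ if and only if
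\begin{equation}\label{tp}
(p-p_0)m_M=(1-p_0)m_I+(p-1)m_R .
\end{equation}

\begin{lemma}\label{triple}
Let $0\le p_0<1<p$ and $m_I<0$, and suppose that
\[
(\tau^2+m_I^2)(1+p_0)=(\tau^2+m_M^2)(p+p_0)=(\tau^2+m_R^2)(p+1)=2 .
\]
Then \eqref{tp} holds if and only if $m_M<0$ and $m_R=p_0m_M$. In that case $m_I^2\le p\tau^2$. If in addition $p\tau^2>1$, then $p-1>p_0^2/2$.
\end{lemma}

\begin{proof}
Set $M=2/\{(1+p_0)(p+p_0)(p+1)\}$ and $c=M(p+p_0+pp_0)-\tau^2$. The hypotheses read
\[
m_I^2=Mp^2+c,\qquad m_M^2=M+c,\qquad m_R^2=Mp_0^2+c .
\]
Condition \eqref{tp} says that an affine function $l$ takes the values $m_I,m_M,m_R$ at $p,1,p_0$. Then $l(x)^2-Mx^2-c$ has three zeros, so that $c=0$ and $l(x)=-\sqrt M\,x$. Conversely, $m_R=p_0m_M$ forces $c=0$, and $m_M<0$ gives the same $l$.

Since $c=0$, we have $m_I^2=Mp^2\le p\tau^2$. If $p\tau^2>1$, then $Mp_0^2=\frac2{p+1}-\tau^2<\frac{p-1}{p(p+1)}$, and $Mp(p+1)\ge\frac12$.
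\end{proof}

\subsection{Reformulation as a free boundary problem}
Let $\Theta=\pi$ for the wedge problem, and $\Theta=\pi+\tw$ for the Riemann problem of \S\ref{s5}.

\begin{problem}[Mach configuration]\label{prob}
Find $\theta_T\in(\tw,\frac\pi2)$, a positive continuous function $S$ on $[\tw,\Theta]$, and a function $p$ on the bounded domain
\[
\Omega=\{\tw<\theta<\Theta,\ 0<r<1/S(\theta)\}
\]
as follows. The graphs $\tau=S(\theta)$ over $[\tw,\theta_T]$ and $[\theta_T,\Theta]$ are denoted by $\Gs$ and $\Gr$, their common point by $T$, and the origin by $O$. The function $S$ is $C^1$ on each of these closed intervals and $C^2$ away from $\theta_T$, and $p\in C(\overline\Omega)\cap C^2(\overline\Omega\setminus\{O,T\})$. Moreover:
\begin{itemize}
\item[(M1)] $\cN p=0$ in $\Omega$, and $p_\theta=0$ and $S'=0$ at $\theta=\tw,\Theta$;
\item[(M2)] \eqref{H}, \eqref{F} and $p>p_-$ hold on $\Gs$ with $p_-=p_0$ and on $\Gr$ with $p_-=1$, except that \eqref{F} is not required at $T$;
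\item[(M3)] $S(\theta_T)=S_I(\theta_T)$, $S>S_I$ on $(\theta_T,\Theta]$, and \eqref{tp} holds at $T$;
\item[(M4)] $p>r^2$ in $\overline\Omega$.
\end{itemize}
\end{problem}

\subsection{Main theorems}
Both theorems hold for either value of $\Theta$.

\begin{theorem}[Existence]\label{thm1}
There is $c_0>0$ such that Problem {\rm\ref{prob}} has a solution whenever
\begin{equation}\label{range}
0<\tw\le c_0,\qquad 0\le p_0\le c_0\tw .
\end{equation}
The shocks are $C^\infty$ away from $T$, and $p\in W^{2,3/2}(\Omega)\cap C^\infty(\overline\Omega\setminus\{O,T\})$. With $\delta:=\tw^{1/18}+p_0/\tw$, the following hold uniformly{\rm:}
\begin{itemize}
\item[(i)] $p>1$ in $\overline\Omega$, and $\theta_T=\frac\pi4+O(p_0+\tw^2)${\rm;}
\item[(ii)] on $\Gr$, including the triple point,
\[
p-1=\frac{24\,\tw^2\,(1+O(\delta))}{\pi^2(3-2\sqrt2\cos\theta)^2},\qquad
r-1=\frac{6\,\tw^2\,(1+O(\delta))}{\pi^2(3-2\sqrt2\cos\theta)^2};
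\]
\item[(iii)] at the foot of the stem, $p=1+\frac4\pi\ln(1+\sqrt2)\,\tw+O(\tw^{5/3})$.
\end{itemize}
\end{theorem}

\begin{theorem}[Non-existence]\label{thm2}
There are $c_1,C_1>0$ such that Problem {\rm\ref{prob}} has no solution when $0<\tw\le c_1$ and $C_1\tw\le p_0<1$.
\end{theorem}

Theorem \ref{thm2} assumes no smallness, monotonicity or convexity of the solution. Regular reflection is impossible in the range \eqref{range}. Indeed, the incident shock would meet the wedge at $r=h/\cos\tw<1$, whereas \eqref{H} places every shock with $p_-=1$ in $\{r>1\}$.

\subsection{Main strategies}
The existence proof has three difficulties. The reflected shock has strength $O(\tw^2)$ and lies in a layer of width $O(\tw^2)$ around the sonic circle, where the problem is nonlinear at leading order. The triple point is a corner between two free boundaries inside this layer. Finally, the derivative condition is not oblique where $S'=0$.

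The key observation is that $b=-p_0(1-p_0)$ on the stem at the sonic state $p=\tau=1$. Thus, for strong shocks, \eqref{F} is close to $p_\theta=0$ near $T$, and the stem acts on the layer as a rigid wall. A radial layer profile therefore remains a good approximation up to $T$.

We pull the problem back to a fixed domain, and use weighted spaces in which the nonlinear operator is uniformly smooth. Its linearization is close to an outer model away from the layer, and to an inner model near the layer. We solve the outer model by complex analysis, which needs no obliqueness, and the inner model by Hardy's inequality. Gluing the two right inverses allows us to apply the contraction principle.

\section{Global Existence of Mach Configurations}\label{s3}

Set $\e:=\sin\tw/\sqrt{1+p_0}$. Throughout this section $\e$ is small, $p_0\le\e$, and all constants are independent of $\e$ and $p_0$. Fix a smooth $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. We use the standard elliptic estimates and trace theorems of \cite{GT,Grisvard}.

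\subsection{The linear approximation}
Let $D=\{r<1,\ \xi<1/\sqrt2\}$, and let $\Gamma_0$ be its chord $\tau=S_0(\theta):=\sqrt2\cos\theta$, $|\theta|<\frac\pi4$. Formulas are written for $0\le\theta\le\pi$. The wall conditions will be imposed by working with functions that are even in $\eta$.

Put $\mu=\sqrt{\tau^2-1}$. The metric $\mu^{-4}\dd\tau^2+\mu^{-2}\dd\theta^2$ is the Klein metric of the hyperbolic plane $\mathbb H=\{r<1\}$. Its Laplacian and the inward unit normal on the geodesic $\Gamma_0$ are
\[
\Delta_{\mathbb H}=\mu^2(\mu^2\partial_\tau^2+\tau\partial_\tau+\partial_\theta^2),\qquad
\partial_n=\mu(\mu^2\partial_\tau-S_0'\partial_\theta).
\]
For $p_0=0$, the linearization of \eqref{pde}, \eqref{H} and \eqref{F} at $(p,S)=(1,S_0)$ in the direction $(v,\phi)$ is, up to nonzero factors,
\begin{equation}\label{out}
\big(\Delta_{\mathbb H}v,\quad (v+S_0\phi+S_0'\phi')|_{\Gamma_0},\quad (\partial_nv-\mu^3(\phi''+\phi))|_{\Gamma_0}\big).
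\end{equation}

\begin{lemma}\label{lin}
The operator \eqref{out} annihilates the pair
\[
P=\frac4\pi\operatorname{artanh}\frac{\mu}{3\tau-2\sqrt2\cos\theta},\qquad
\Psi(\theta)=-\frac4\pi\int_\theta^{\pi/4}\frac{\sin(\vartheta-\theta)}{\sqrt{\cos2\vartheta}}\,\dd\vartheta .
\]
Moreover, $\Psi'(0)=\sqrt2$, and $\Psi-\sqrt2\sin\theta$ is even.
\end{lemma}

\begin{proof}
We have $P=\frac4\pi\ln\coth\frac d2$, where $d$ is the hyperbolic distance to $(\frac{2\sqrt2}3,0)\notin\overline D$. Hence $P$ is harmonic in $D$. On $\Gamma_0$, $\mu^2=\cos2\theta=1-S_0'^2$ and $3\tau-2\sqrt2\cos\theta=\tau$. Therefore
\[
P_\tau=\tfrac4\pi\big(\tfrac{\tau^2}\mu-3\mu\big),\quad P_\theta=\tfrac8\pi\mu S_0',\quad
P'=\tfrac{4S_0'}{\pi\mu},\quad \partial_nP=-\tfrac4\pi\mu^2,\quad \Psi''+\Psi=-\tfrac4{\pi\mu}.
\]
Thus the third component of \eqref{out} vanishes. The second has zero derivative and vanishes at $\theta=\frac\pi4$. Finally, $\Psi'(0)=\frac4\pi\int_0^{\pi/4}\cos\vartheta\,(\cos2\vartheta)^{-1/2}\dd\vartheta=\sqrt2$, and $\Psi''+\Psi$ is even.
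\end{proof}

We introduce coordinates near the sonic arc. Let $x=\tau-1$ and
\[
K(\theta)=\frac{4\sqrt2}{\pi(3-2\sqrt2\cos\theta)},\qquad\text{so that } P=K\sqrt x\,(1+O(x)).
\]
Choose a smooth function $y(x,\theta)$ near $\{x=0,\ \frac\pi4\le\theta\le\pi\}$ that equals $\int_{\pi/4}^\theta K^{-1}$ at $x=0$, vanishes on the line $\tau=S_0(\theta)$, and is independent of $x$ near $\theta=\pi$. Let $L=y(0,\pi)$, let $k(y)$ be the value of $K^2$ at $x=0$, and set
\[
\rho=\sqrt{x/k(y)},\qquad z=\rho/\e,\qquad Y=y/\e .
\]
For a small fixed $\rho_0$, the \emph{collar} is $\{0<\rho\le3\rho_0,\ 0\le y\le L\}$. Extend $\rho$ to a smooth even function on $D$ that exceeds $3\rho_0$ off the collar. Then $P\ge c\rho$ in $D$. In the collar,
\begin{equation}\label{asy}
P=k\rho\,(1+O(\rho^2)),\quad \Psi=-\tfrac23k(0)^2\rho^3(1+O(\rho^2)),\quad \mu^2=2k\rho^2(1+O(\rho^2)),
\end{equation}
where the factors in parentheses are smooth functions of $(\rho^2,y)$.

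\subsection{Function spaces and the fixed boundary problem}
The fixed domain is $D_\e=D\cap\{z>\frac34\}$. Let $\Gamma_\e$ be its straight side and $R_\e=\{z=\frac34\}$ its curved side.

For $\ell=\frac34\e2^n\le\rho_0/4$ with $n\ge0$, and $y_Q\in\ell\,\mathbb Z\cap[0,L)$, the rectangle
\[
Q=\{\hat\rho\in[1,4],\ \hat y\in[0,2]\},\qquad \hat\rho=\rho/\ell,\quad \hat y=(y-y_Q)/\ell,
\]
is called a \emph{collar cell} of size $\ell$. Values for $y>L$ are given by reflection. There is one more cell, the \emph{core} $\{\rho\ge\rho_0/4\}$, with Cartesian coordinates and size $\ell=1$. For even functions on $D_\e$, and on $\Gamma=\Gamma_\e$ or $R_\e$, define
\[
\|v\|_{\cH^j}^2=\sum_Q\Big(\frac\e\ell\Big)^{2/3}\|v\|^2_{W^{j,3/2}(Q)},\qquad
\|f\|_{\cB^j}^2=\sum_Q\Big(\frac\e\ell\Big)^{2/3}\|f\|^2_{W^{j-2/3,3/2}(Q\cap\Gamma)}.
\]
All local norms are taken in the cell coordinates. Set
\begin{align*}
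\mathcal X&=\{\bv=(v,s,\psi)\in\cH^2\times\cB^3(R_\e)\times\cB^3(\Gamma_\e):\ \psi=0\text{ at }z=\tfrac34\},\\
\mathcal Y&=\cH^0\times\cB^2(\Gamma_\e)\times\cB^1(\Gamma_\e)\times\cB^2(R_\e)\times\cB^1(R_\e)\times\mathbb R .
\end{align*}
We number the components of $\mathcal Y$ from $0$ to $5$.

The following facts hold on each cell. The trace space of $W^{j,3/2}$ is $\cB^j$ for $j=1,2$. We have $W^{1,3/2}\subset L^6$, $W^{2,3/2}\subset W^{1,3}\cap C^{2/3}$, and $\cB^3\subset W^{2,3}$ on an interval. The spaces $W^{1,3}$, $\cB^2$ and $\cB^3$ are algebras on which smooth functions act smoothly. The first two act by multiplication on $W^{1,3/2}$ and $\cB^1$, respectively.

For small $\bv\in\mathcal X$, we define a map $\Phi$ from $D_\e$ to the physical plane in three steps.

\smallskip
(a) Let $\Phi_1$ be the identity off the collar. In the collar, it preserves $y$ and sets
\[
x=k(y)\{\rho^2-\e\rho\,\chi(\rho/\rho_0)+\e^2\chi(z)s(y)\}.
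\]

(b) Let $\Lambda(\tau,\theta)=(\tau,\theta+\lambda(\tau,\theta))$, where $\lambda$ is $O(\e)$ with all its derivatives and is independent of $\tau$ for $\tau\ge2$. We require that $\lambda=\tw$ near $\theta=0$, that $\lambda=\Theta-\pi$ near $\theta=\pi$, and that $\lambda=\arccos(h\tau)-\arccos(\tau/\sqrt2)$ in a fixed neighborhood of $(\tau,\theta)=(1,\frac\pi4)$. Write $(\tilde\tau,\tilde\theta)=\Lambda\circ\Phi_1$. Then $\tilde\tau=S_I(\tilde\theta)$ on the part of $\Gamma_\e$ in the collar.

\smallskip
(c) On $\Gamma_\e$, set
\[
\varphi=\e\Psi\Big(1-\frac{3\e}{4\rho}\chi(\rho/\rho_0)\Big)+\e^2\rho^2\psi,\qquad e=S_I(\tilde\theta)-\tilde\tau+\varphi .
\]
Since $h^{-1}\sin\tw=\sqrt2\,\e$, Lemma \ref{lin} shows that $S_I(\theta+\tw)+\e\Psi(\theta)$ is even. Hence $e$ extends evenly across $\theta=0$ with no loss of regularity. Extend $e$ into $D_\e$ by composing it with a fixed smooth retraction onto $\Gamma_0$ and multiplying by a fixed cut-off that vanishes near $O$. Both are chosen symmetric, and so that the extension is $\chi(y/\rho)\,e(\rho)$ in the collar. Define $\Phi=(\tilde\tau+e,\tilde\theta)$.

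\smallskip
The stem is $\Phi(\Gamma_\e)$, on which $S=S_I+\varphi$, and the reflected shock is $\Phi(R_\e)$. Since $\varphi=0$ at $z=\frac34$, they meet on the incident shock. The pressure is defined by
\begin{equation}\label{ansatz}
p\circ\Phi=1+\e P+\e^2v .
\end{equation}
Let $F(\bv)=(F_0,\dots,F_5)$ consist of the following expressions, pulled back by $\Phi$:
\begin{equation}\label{Fdef}
\begin{aligned}
&F_0=\e^{-2}\mu^2\cN p &&&&\text{in }D_\e,\\
&F_1=\e^{-2}\Big(p+p_0-\frac2{S^2+S'^2}\Big),&&F_2=\e^{-2}\mu\,(\cF p-b\kappa)&&\text{on }\Gamma_\e,\\
&F_3=\e^{-2}\Big(p+1-\frac2{S^2+S'^2}\Big),&&F_4=\e^{-2}(\cF p-b\kappa)&&\text{on }R_\e,\\
&F_5=\e^{-1}(m_R-p_0m_M).
\end{aligned}
\end{equation}
Here $\mu$ is evaluated at the point of $D_\e$. Our aim is to solve $F(\bv)=0$.

\subsection{Estimates for the nonlinear operator}
The outer model $\Lout(v,\psi)$ is \eqref{out} with $\phi=\rho^2\psi$. For the inner model, define $m$, $A$ and the good unknown $g$ by
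\begin{equation}\label{good}
m=\frac{z^2}{2z-1},\qquad A=\frac{z^3}{2z-1},\qquad \frac vk=mg+\frac{\chi(z)s}{2z-1},
\end{equation}
and set
\begin{equation}\label{in}
\begin{aligned}
\Lin_0&=2km\{(Ag_z)_z+z^2g_{YY}\},&
\Lin_3&=k(mg+6s),\\
\Lin_1&=v+\frac{(z^2\psi)_z}{k(2z-1)}+\frac{kz\chi'(z)}{2z-1}\,s(0),\quad&
\Lin_4&=k\{Ag_z-2(mg+6s)-\tfrac34s_{YY}\},\\
\Lin_2&=\sqrt2\,kzm\,g_Y,&
\Lin_5&=\sqrt k\,s_Y(0).
\end{aligned}
\end{equation}
On a given cell, all these operators involve $\bv$ only on a bounded number of neighboring cells. The norm of an operator on a cell refers to these local norms.

\begin{lemma}\label{nonlin}
The map $F:\mathcal X\to\mathcal Y$ is $C^1$ on a ball about $0$ of fixed radius, and{\rm:}
\begin{itemize}
\item[(i)] $\|DF(\bv)-DF(0)\|\le C\|\bv\|${\rm;}
\item[(ii)] on a collar cell, $DF(0)-\Lin$ has norm at most $C(\ell+p_0/\e)${\rm;}
\item[(iii)] on any cell with $\ell\ge2\e$, $DF(0)-\Lout$ has norm at most $C\e/\ell${\rm;}
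\item[(iv)] $\|F(0)\|_{\mathcal Y}\le C(\e^{1/18}+p_0/\e)$.
\end{itemize}
\end{lemma}

\begin{proof}
On a cell, put $\zeta=\e/\ell\le\frac43$, $\hat\bv=\zeta^2\bv$ and $\hat F=\zeta^2F$. Then $DF=D\hat F$, where $\hat F$ is differentiated in $\hat\bv$. The local norm of $\hat\bv$ is at most $C\zeta^{5/3}\|\bv\|_{\mathcal X}$. In Step 1, an $O$-term is bounded as indicated together with its first two derivatives in $\hat\bv$.

\smallskip
1. \emph{Rescaling.} On a collar cell, write the physical variables as
\[
\tau=1+\ell^2\hat x,\qquad \theta={\rm const}+\ell\hat\theta,\qquad p=1+\ell^2\hat w,\qquad \varphi=\ell^4\hat\varphi .
\]
By \eqref{asy} and the definition of $\Phi$,
\begin{equation}\label{scaled}
\begin{aligned}
\hat w&=\zeta\big(k(y)\hat\rho+O(\ell^2)\big)+\hat v,&
\hat\varphi&=-\tfrac23\zeta\big(k(0)^2+O(\ell^2)\big)\hat\rho^2(\hat\rho-\tfrac34\zeta)+\hat\rho^2\hat\psi,\\
\hat x&=\tilde x+\ell^2\chi(y/\rho)\hat\varphi,&
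\tilde x&:=k(y)\big(\hat\rho^2-\zeta\hat\rho+\chi(z)\hat s\big),\\
\hat\theta&=\sqrt{k(y_Q)}\,\hat y+O(\ell).
\end{aligned}
\end{equation}
The term $\chi(z)\hat s$ occurs only when $\zeta>\frac12$. Since $2\hat\rho-\zeta\ge\frac23$ and $\rho_0$ is small, the Jacobian matrix of $(\hat x,\hat\theta)$ and its inverse are bounded in $W^{1,3}$ for small $\hat\bv$.

On the stem, $\dd/\dd\theta=\ell^{-2}S_I'\,\partial$, where $\partial=\dd/\dd\tilde x$ and
\[
S_I'=-\big(h^{-2}-(1+\ell^2\tilde x)^2\big)^{1/2}=-1+O(\ell^2+p_0).
\]
There we also have $b=O(\ell^2+p_0)$, $\varphi'=\ell^2S_I'\partial\hat\varphi$, and
\[
S^2+S'^2=h^{-2}+2S_I\varphi+2S_I'\varphi'+\varphi^2+\varphi'^2,\qquad
\kappa=S_I'\partial(S_I'\partial\hat\varphi)+\ell^4\hat\varphi .
\]
On the reflected shock, $S'=\ell\hat x'$ and $S''=\hat x''$, where a prime on $\hat x$ means $\dd/\dd\hat\theta$. With $\hat a=a/\ell^2=2\hat x+\ell^2\hat x^2+\hat w/p$, substitution in \eqref{Fdef} gives
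\begin{equation}\label{Fhat}
\begin{aligned}
\hat F_0&=(\mu/\ell)^2\{\hat a\hat w_{\hat x\hat x}+\tau\hat w_{\hat x}+p^{-2}\hat w_{\hat x}^2+\hat w_{\hat\theta\hat\theta}\},\\
\hat F_1&=\hat w+\partial\hat\varphi+O(\ell^2+p_0),\\
\hat F_2&=(\mu/\ell)\hat w_{\hat\theta}+O(\ell+p_0/\ell),\\
\hat F_3&=\hat w+4\hat x+2\hat x'^2+O(\ell^2),\\
\hat F_4&=(\hat w+2\hat x)\hat w_{\hat x}-\hat x'\hat w_{\hat\theta}-(3\hat w+8\hat x)(1+\hat x'')+O(\ell^2),\\
\hat F_5&=\zeta\hat x'+O(p_0/\ell).
\end{aligned}
\end{equation}
The $O$-terms in $\hat F_1$ and $\hat F_2$ vanish when $\hat w=\hat\varphi=0$. By the embeddings and product rules above, $\hat F$ has uniformly bounded first and second derivatives on a fixed ball.

The same holds on the core, where only the origin needs comment. Near $O$,
\begin{equation}\label{origin}
\tau^2\cN p=\Delta p-(r\partial_r+1)\,r\partial_r\ln p,
\end{equation}
and $\Phi$ merely replaces $\partial_\theta$ by $(1+\lambda_\theta)^{-1}\partial_\theta$. By Hardy's inequality for the exponent $\frac32<2$, the operators $r^{-2}\partial_\theta$ and $r^{-2}\partial_\theta^2$ are bounded from $W^{2,3/2}$ to $L^{3/2}$. So this replacement is an $O(\e)$ perturbation. Summing over the cells proves the first assertion and (i).

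\smallskip
2. \emph{The inner model.} In \eqref{scaled}--\eqref{Fhat}, freeze $k$ and drop the terms of order $\ell$ and $p_0/\ell$. This changes $DF(0)$ by $O(\ell+p_0/\e)$. The variables $W=\hat w/(\zeta^2k)$ and $X=\hat x/(\zeta^2k)$ then satisfy
\[
W=z+v/k,\qquad X=z^2-z+\chi(z)s(Y).
\]
Regard $W$ as a function of $(X,Y)$, and let $J=(W+2X)W_X-W$. Components $0,2,3,4$ become
\begin{gather*}
2kz^2(J_X+W_{YY}),\qquad \sqrt2\,kzW_Y,\qquad k(W+4X+2s_Y^2),\\
k\{J-2(W+4X)-s_YW_Y-(3W+8X)s_{YY}\},
\end{gather*}
and component $5$ becomes $\sqrt k\,s_Y(0)$. Component $1$ becomes
\[
kz+v+\frac{-k^2z(2z-1)+(z^2\psi)_z}{k\,(2z-1+\chi'(z)s(0))}.
\]
At $\bv=0$, we have $W_X=(2z-1)^{-1}$ and $J\equiv W_Y\equiv0$. On $z=\frac34$, we also have $W+4X=0$ and $3W+8X=\frac34$. Thus all six expressions vanish at $\bv=0$.

At fixed $(X,Y)$, the first variation of $W$ is $mg$, by \eqref{good}. That of $J$ is $(z^3g)_X-3mg=Ag_z$. This gives \eqref{in} with frozen $k$. Unfreezing $k$ costs $O(\ell)$, and (ii) follows.

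\smallskip
3. \emph{The outer model.} Regard $\hat F_0,\hat F_1,\hat F_2$ as functions of the amplitudes $(\hat w,\hat\varphi)$ and the geometric data $(\tilde x,\hat x,\hat\theta,p_0/\ell)$. On the core, these are $(p-1,\varphi)$ and $(\Phi,p_0)$. By the formulas of Step 1, these functions are uniformly smooth, and they vanish whenever the amplitudes do.

At $\bv=0$, the amplitudes are $\zeta(P/\ell,\Psi/\ell^3)+O(\zeta^2)$. The geometric data differ by $O(\zeta)$ from those of the identity map with $p_0=0$. For the latter data, the linearization at zero amplitude is \eqref{out}. Taylor's formula gives (iii). Together with Lemma \ref{lin}, it also gives $\hat F_j(0)=O(\zeta^2)$, that is,
\begin{equation}\label{crude}
F_j(0)=O(1)\quad\text{on every cell},\qquad j=0,1,2 .
\end{equation}

4. \emph{The residual.} Let $\bv=0$ on a collar cell. By \eqref{scaled},
\[
\hat w=\zeta\,\omega(\hat x,k(y))+O(\zeta\ell^2),\qquad
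\omega(\hat x,k)=\tfrac12\zeta k+\sqrt{k\hat x+\tfrac14\zeta^2k^2}.
\]
For each constant $k$, the function $w=\zeta\omega$ solves $((w+2\hat x)w_{\hat x}-w)_{\hat x}=0$. Moreover, $k(y)=k(y_Q)+c_Q\ell\hat\theta+O(\ell^2)$ with a bounded constant $c_Q$. These expansions hold with all derivatives. Hence the $\hat x$-derivatives and the second $\hat\theta$-derivative of $k(y)$ are $O(\ell^2)$, and $\hat F_0(0)=O(\zeta\ell^2)$.

Next, $\hat w+\partial\hat\varphi=O(\zeta\ell^2)$, $\hat w_{\hat\theta}=O(\zeta\ell)$, and the amplitudes are $O(\zeta)$. So $\hat F_1(0)$ and $\hat F_2(0)$ are $O(\zeta(\ell+p_0/\ell))$.

There are $O(1/\ell)$ cells of size $\ell$, and one of them meets $\Gamma_\e$. Using \eqref{crude} and summing over dyadic $\ell$, we obtain
\begin{align*}
\|F_0(0)\|^2&\le C\sum_\ell\ell^{-1}(\e/\ell)^{2/3}\min\{1,\ell^3/\e\}^2\le C\e^{1/9},\\
\|F_1(0)\|^2+\|F_2(0)\|^2&\le C\sum_\ell(\e/\ell)^{2/3}\big(\min\{1,\ell^2/\e\}+p_0/\e\big)^2\le C\big(\e^{1/3}+(p_0/\e)^2\big).
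\end{align*}
By Step 2, $F_3(0)$ and $F_4(0)$ are $O(\e)$ on each of $O(1/\e)$ cells, so their norms are $O(\e^{1/2})$. Finally, $F_5(0)=O(\e+p_0/\e)$. This proves (iv).
\end{proof}

\subsection{The outer and inner linear problems}
For the outer problem we use the same norms on all of $D$, allowing every integer $n$ in the definition of the cells. The cells are uniformly comparable to unit balls of $\mathbb H$, and the weight is a constant multiple of $\rho^{-1/3}$, up to bounded factors. The constant plays no role in the next lemma.

\begin{lemma}\label{outer}
The operator $\Lout:\cH^2(D)\times\cB^3(\Gamma_0)\to\cH^0(D)\times\cB^2(\Gamma_0)\times\cB^1(\Gamma_0)$ has a bounded right inverse $\cG^{\rm out}$.
\end{lemma}

\begin{proof}
Let $(f_0,f_1,f_2)$ be given.

\smallskip
1. Extend $f_0$ by zero to $\mathbb H$, and let $\omega=(1-r^2)^{-1/6}$. In the hyperbolic metric, $|\nabla\ln\omega|\le\frac13$ and $\int|\nabla u|^2\ge\frac14\int u^2$. Therefore the form $\int\nabla(u/\omega)\cdot\nabla(\omega\tilde u)$ is coercive on $H^1(\mathbb H)$. Since $H^1\subset L^3$ on unit balls, $\omega f_0\in H^{-1}(\mathbb H)$. The Lax-Milgram theorem and the interior $W^{2,3/2}$ estimate give an even $v_1\in\cH^2(D)$ with $\Delta_{\mathbb H}v_1=f_0$.

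\smallskip
2. Define $Z=\sigma+i\nu$ by
\[
\tanh\sigma=\frac{\sin\theta}{\sqrt2\,\tau-\cos\theta},\qquad \tan\nu=\frac{\tau-\sqrt2\cos\theta}\mu .
\]
This maps $D$ isometrically onto the strip $0<\nu<\frac\pi2$ with the metric $|\dd Z|^2/\cos^2\nu$, and $\rho\simeq e^{-|\sigma|}\cos\nu$. On $\Gamma_0=\{\nu=0\}$, we have $\partial_n=\partial_\nu$, $\dd\theta=\mu^2\dd\sigma$ and $\sin\theta=\mu\sinh\sigma$.

We seek a harmonic $v_2$ such that $v=v_1+v_2$ satisfies
\begin{equation}\label{obl}
\mu\,(v-f_1)_\sigma=\sqrt2\sin\theta\,(v_\nu-f_2)\qquad\text{on }\Gamma_0 .
\end{equation}
This reads $\partial_\sigma v_2-\sqrt2\sinh\sigma\,\partial_\nu v_2=G/\mu$, where
\[
G=\mu(f_1-v_1)_\sigma+\sqrt2\sin\theta\,(\partial_\nu v_1-f_2)
\]
is odd and has finite $\cB^1$ norm. Let $\Xi$ be the holomorphic function with $\Xi(i\pi/2)=0$ whose real part is the Poisson integral of $G/\mu$ on $\nu=0$ and of $0$ on $\nu=\frac\pi2$. Define
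\[
v_2={\rm Re}\int_{i\pi/2}^Z\frac{\Xi(Z')\,\dd Z'}{1-i\sqrt2\sinh Z'} .
\]
The denominator has real part at least $1$ and modulus comparable to $e^{|\sigma|}$, and it is real on $\nu=\frac\pi2$. Thus $v_2$ is harmonic and even, vanishes on $\nu=\frac\pi2$, and yields \eqref{obl}.

Let $G_n$ be the $W^{1/3,3/2}$ norm of $G$ on $|\sigma-n|<2$. Let $R_n$ and $N_n$ be the Euclidean $W^{1,3/2}$ norms of ${\rm Re}\,\Xi$ and $\nabla v_2$ on the corresponding part of the strip. The Poisson kernel decays like $e^{-2|\sigma|}$. By this and the Cauchy-Riemann equations,
\[
e^{-|n|}R_n\le C\sum_je^{-|n-j|}G_j,\qquad
N_n\le C\sum_{|j|\le|n|}e^{-(|n|-|j|)}\,e^{-|j|}R_j .
\]
Young's inequality gives $\sum e^{2|n|/3}N_n^2\le C\sum e^{2|n|/3}G_n^2$.

Since $v_2$ is harmonic and vanishes on $\nu=\frac\pi2$, its norm on a cell with $\sigma\approx n$ and $\cos\nu\simeq d$ is at most $CdN_n$. There are $O(1/d)$ such cells, and $\sum d^{\,2-1-2/3}<\infty$ over dyadic $d\le1$. Hence $v_2$ is bounded in $\cH^2(D)$ by the data.

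\smallskip
3. The vector $(\sqrt2\sin\theta,\mu)$ has unit length. By \eqref{obl}, there is an even $q\in\cB^1(\Gamma_0)$ with
\[
(v-f_1)_\sigma=\sqrt2\sin\theta\;q,\qquad v_\nu-f_2=\mu q .
\]
For $\sigma\ge0$, set $\phi=\int_\sigma^\infty\sin(\theta(\tilde\sigma)-\theta(\sigma))\,q(\tilde\sigma)\,\dd\tilde\sigma$. Then $\mu^2(\phi''+\phi)=q$, and
\[
|\phi'|+\mu^{-2}|\phi|\le C\int_\sigma^\infty|q|,\qquad \partial_\sigma\phi=\mu^2\phi',\qquad \partial_\sigma\phi'=q-\mu^2\phi .
\]
By Young's inequality, $\phi/\rho^2$ is bounded in $\cB^3$ on $\sigma\ge0$. The third component of \eqref{out} equals $f_2$. The second has the same derivative as $f_1$, and both tend to $0$ as $\sigma\to\infty$, so it equals $f_1$.

Finally, subtract $\phi'(0)(P,\Psi)/\sqrt2$ from $(v,\phi)$. This pair has finite norm by \eqref{asy}. Now $\phi'(0)=0$, so the even extension of $\phi$ solves $\mu^2(\phi''+\phi)=q$ on $\Gamma_0$. Therefore $\psi=\phi/\rho^2\in\cB^3(\Gamma_0)$.
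\end{proof}

\begin{lemma}\label{inner}
For $f\in\mathcal Y$ supported in $\{\rho\le\rho_0/8\}$, there is a solution $\cG^{\rm in}f$ of $\Lin\bv=f$ on $D_\e\cap\{\rho\le\rho_0\}$, linear in $f$, with $\psi=0$ at $z=\frac34$. Its $\mathcal X$ norm over the collar cells is at most $C\|f\|_{\mathcal Y}$.
\end{lemma}

\begin{proof}
1. \emph{Reduction.} Only $\Lin_1$ contains $\psi$, so we leave it to the end. Choose a smooth $s$ supported near $Y=0$ with $\Lin_5=f_5$. By the trace theorem, choose $g$ supported near $R_\e$ with $\Lin_3=f_3$.

Next add to $g$ a function that vanishes on $R_\e$ and makes $\Lin_2=f_2$. No compatibility condition arises at the corner. Indeed, odd reflection across $z=\frac34$ is bounded on $W^{1/3,3/2}$, so we may lift the reflected Neumann datum and take the odd part of the lift. These liftings are made on each cell and summed by a partition of unity, so they are uniformly bounded.

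We may thus assume that $f_2=f_3=f_5=0$. Set $s=-mg/6=-\frac3{16}g$ on $R_\e$, and reflect the data evenly across $Y=0$ and $Y=L/\e$. It remains to solve
\begin{equation}\label{vent}
(Ag_z)_z+z^2g_{YY}=\frac{f_0}{2km},\qquad
\Big(Ag_z+\frac9{64}g_{YY}\Big)\Big|_{z=3/4}=\frac{f_4}k
\end{equation}
for $Y\in\mathbb R/(2L/\e)\mathbb Z$ and $\frac34<z<2\rho_0/\e$. We impose $g=0$ at $z=2\rho_0/\e$.

\smallskip
2. \emph{Weak solution.} Let $\mathcal V$ be the Hilbert space of functions that vanish at $z=2\rho_0/\e$, with
\[
\|u\|_{\mathcal V}^2=\iint z^2|\nabla u|^2\,\dd z\,\dd Y+\int_{z=3/4}u_Y^2\,\dd Y .
\]
Expanding $\int(zu_z+u/2)^2\dd z\ge0$ gives Hardy's inequality
\[
\int z^2u_z^2\,\dd z\ge\tfrac14\int u^2\,\dd z+\tfrac38u(\tfrac34)^2 .
\]
Hence $\|u\|_{\mathcal V}^2$ controls $\sum_Q\|zu\|_{H^1(Q)}^2$ and the squared $H^1$ norm of $u|_{z=3/4}$.

Let $\omega=(z+1)^{-1/3}$. Write $g=u/\omega$, and test \eqref{vent} with $\omega\tilde u$. The resulting bilinear form is bounded on $\mathcal V$, and on the diagonal it equals
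\[
\iint\Big(Au_z^2-\frac{A\,u^2}{9(z+1)^2}+z^2u_Y^2\Big)+\frac9{64}\int_{z=3/4}u_Y^2 .
\]
For $z\ge\frac34$, we have $\frac12z^2\le A\le\frac12(z+1)^2$. So the first two terms are at least $\frac5{18}\iint z^2u_z^2$, and the form is uniformly coercive. Since $m\simeq z$, the functional given by the data is at most
\[
C\sum_Q(\e/\ell)^{1/3}\|f_0\|_{L^{3/2}(Q)}\|z\tilde u\|_{L^3(Q)}+C\|f_4\|_{L^2(\dd Y)}\|\tilde u|_{z=3/4}\|_{L^2(\dd Y)}
\le C\|f\|_{\mathcal Y}\|\tilde u\|_{\mathcal V}.
\]
The Lax-Milgram theorem gives a unique, hence even, solution with $\|u\|_{\mathcal V}\le C\|f\|_{\mathcal Y}$.

\smallskip
3. \emph{Regularity.} Away from $R_\e$, interior estimates bound $mg$ in $\cH^2$. On $R_\e$, the conormal derivative $Ag_z$ lies locally in $H^{-1/2}$. The boundary condition then puts the trace of $g$ in $H^{3/2}\subset W^{4/3,3/2}$ locally. The estimate for the Dirichlet problem gives $g\in W^{2,3/2}$ up to $R_\e$. Then $g_z\in\cB^1$, and the boundary condition gives $s\in\cB^3$. All these estimates are local and uniform, so they can be summed. By evenness, $g_Y=0$ and $s_Y=0$ at $Y=0$.

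\smallskip
4. Define $v$ by \eqref{good}, and solve $\Lin_1=f_1$ by
\[
\psi(z)=\frac k{z^2}\int_{3/4}^z\big\{(2\tilde z-1)(f_1-v)-k\tilde z\chi'(\tilde z)s(0)\big\}\,\dd\tilde z .
\]
The data on the $j$-th cell of $\Gamma_\e$ contribute to the norm of $\psi$ on the $n$-th cell with a factor $O(4^{j-n})$, for $j\le n$. Young's inequality bounds $\psi$ in $\cB^3$.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
1. \emph{Solution of $F(\bv)=0$.} Let $\varkappa=\ln z/|\ln\e|$. Choose fixed smooth functions $\alpha_1,\alpha_2,\gamma_1,\gamma_2$ of $\varkappa$ with $\alpha_1+\alpha_2=1$ and
\[
\begin{gathered}
\alpha_2=0\ \text{ for }\varkappa\le\tfrac25,\qquad \gamma_2=1\ \text{ for }\varkappa\ge\tfrac25,\qquad \gamma_2=0\ \text{ for }\varkappa\le\tfrac15,\\
\alpha_1=0\ \text{ for }\varkappa\ge\tfrac35,\qquad \gamma_1=1\ \text{ for }\varkappa\le\tfrac35,\qquad \gamma_1=0\ \text{ for }\varkappa\ge\tfrac45 .
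\end{gathered}
\]
Set
\[
\cG_0f=\gamma_1\cG^{\rm in}(\alpha_1f)+\gamma_2\cG^{\rm out}(\alpha_2f),
\]
where the second term has $s=0$. We have $\ell\le C\e^{1/5}$ on the support of $\gamma_1$, and $\e/\ell\le C\e^{1/5}$ on the support of $\gamma_2$. In the cell coordinates, the derivatives of $\gamma_j$ are $O(1/|\ln\e|)$. The same therefore holds for their commutators with the model operators. Lemmas \ref{nonlin}--\ref{inner} give
\[
\|DF(0)\cG_0-I\|\le C\big(\e^{1/5}+p_0/\e+1/|\ln\e|\big).
\]

For small $c_0$, $DF(0)$ thus has a uniformly bounded right inverse $\cG$. By Lemma \ref{nonlin}(i), the map $f\mapsto f-F(\cG f)$ has Lipschitz constant at most $\frac12$ on a fixed ball of $\mathcal Y$. By Lemma \ref{nonlin}(iv), it maps this ball into itself if $c_0$ is small. Its fixed point gives $\bv=\cG f$ with
\begin{equation}\label{bound}
F(\bv)=0,\qquad \|\bv\|_{\mathcal X}\le C\delta .
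\end{equation}

2. \emph{Properties of the solution.} The map $\Phi_1$ is increasing in $\rho$ for fixed $y$, and $\Lambda$ is a diffeomorphism. By \eqref{scaled}, $\Lambda\circ\Phi_1$ maps the two sides of $D_\e$ to graphs over $\theta$. Step (c) is increasing in $\tau$ for fixed $\theta$. So $\Phi$ is a homeomorphism, $C^1$ away from $O$, from the upper half of $D_\e$ onto a domain $\Omega$ as in Problem \ref{prob}.

On the stem, $S'=S_I'+O(\e)$, and on the reflected shock, $S'=O(\e)$. In particular, $m_M<0$, and $S>S_I$ for $\theta>\theta_T$. By \eqref{bound}, $|v|\le C\delta z^{1/3}$ and $|s|\le C\delta$. Since $P\ge c\e z$, \eqref{ansatz} gives $p>1$. On the collar cells,
\[
\hat a=k\hat\rho(2\hat\rho-\zeta)+O(\ell^2+\delta)>0,
\]
and clearly $a>0$ on the core. This is (M4). Condition (M3) follows from $F_5=0$ and Lemma \ref{triple}. Conditions (M1) and (M2) follow from $F_0=\dots=F_4=0$ and evenness, given the regularity proved in Step 3.

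On $R_\e$, we have $p-1=\e^2k\,(\frac34+O(\delta))$ and $\tau-1=\e^2k\,(-\frac3{16}+O(\delta))$. At the foot of $\Gamma_0$, $P=\frac4\pi\ln(1+\sqrt2)$. Together with $\cos\theta_T=hS(\theta_T)$, this proves (i)--(iii).

\smallskip
3. \emph{Regularity.} Away from $O$ and the shocks, $p$ is smooth by interior estimates and reflection. Near a shock point other than $T$, \eqref{Hd} and \eqref{F} give
\[
\bm\beta(\theta)\cdot\nabla p:=b\,p'+(p+p_-)^2S'\cF p=0\qquad\text{on the shock},
\]
where $\nabla=(\partial_\tau,\partial_\theta)$ and $\bm\beta\in W^{1,3}$. The forms $p'$ and $\cF p$ are linearly independent, and $b=[p]>0$ where $S'=0$. Hence $\bm\beta\ne0$, and $\kappa$ is a smooth function of $(S,S',p,\nabla p)$.

Let $u=\bm\beta\cdot\nabla p$ and $u^*=\bm\beta^\perp\cdot\nabla p$. Equation \eqref{pde} and ${\rm curl}\,\nabla p=0$ form an elliptic system for $(u,u^*)$. Solving it for $\nabla u^*$ gives
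\[
\nabla^\perp u^*=\mathsf A\nabla u+\bm f,\qquad |\bm f|\le C(1+|\bm\beta'|+|\nabla p|)\,|\nabla p|,
\]
with $\mathsf A$ continuous and definite. Thus $\dv(\mathsf A\nabla u+\bm f)=0$, and $u=0$ on a $C^1$ arc. For such a problem, a $W^{1,3/2}$ solution is locally in $W^{1,q}$ up to the arc when $\bm f\in L^q$, $\frac32\le q<\infty$; see \cite[\S5.5]{Morrey}.

Initially $\bm f\in L^2$, so $p\in W^{2,2}$. Then $\bm f\in L^{5/2}$, so $p\in C^{1,1/5}$. It follows that $S\in C^{2,1/5}$ and $\bm\beta\in C^{1,1/5}$. Repeated Schauder estimates for $u$ now show that $p$ and $S$ are $C^\infty$. \qed

\section{Optimality of the Range of Shock Strengths}\label{s4}

We prove Theorem \ref{thm2}. Let $(p,S,\theta_T)$ be any solution of Problem \ref{prob} with $p_0>0$. After reflection, the points of the walls other than $O$ are interior points, and the ends of the shocks on the walls are points of a $C^2$ boundary. Note that $\cF p$ is a derivative of $p$ in a direction pointing into $\Omega$.

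By Lemma \ref{triple}, $m_R<0$. So the minimum $S_*$ of $S$ on $[\theta_T,\Theta]$ is attained at a point $P_*\ne T$, where $S'=0$ and $\kappa\ge S_*$. Let $p_*=p(P_*)$ and $w_*=p_*-1$. By \eqref{H}, $S_*^2=2/(p_*+1)$, and $p_*$ is the maximum of $p$ on $\Gr$. Lemma \ref{triple} and \eqref{F} then give
\begin{equation}\label{star}
w_*>\frac{p_0^2}2,\qquad a_*:=a(P_*)=\frac{w_*}{p_*(p_*+1)},\qquad p_\tau(P_*)\ge\frac{w_*S_*}{a_*}\ge2 .
\end{equation}

\begin{lemma}\label{maxp}
The maximum of $p$ is attained at the foot of the stem, and $S'<0$ on $(\tw,\theta_T)$. For small $\tw$, $\max p\le1+C_2\tw$ with an absolute constant $C_2$.
\end{lemma}

\begin{proof}
Let $\tau_1$ be large and $0<\gamma\le1$. At a local maximum of $p-\gamma\ln\ln\tau$ in $\{\tau>\tau_1\}$, we would have $\cN p\le\gamma\{-(\ln\tau)^{-2}+O(\tau^{-2})\}<0$. Letting $\gamma\to0$, we see that $\max p$ is attained at a point other than $O$. By \eqref{star}, $\max p>p_*$. The strong maximum principle therefore places the maximum on $\Gs\setminus\{T\}$, say at $\theta=\theta_1$.

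There $p'=0$, and $\cF p<0$ by Hopf's lemma. Hence \eqref{Hd} and \eqref{F} give $S'=0$ and $\kappa<0$, so that $S''(\theta_1)<0$. If $\theta_1>\tw$, the minimum of $S$ on $[\tw,\theta_1]$ is a critical value smaller than $S(\theta_1)$. By \eqref{H}, the pressure is larger there, which is impossible. So $\theta_1=\tw$.

With $S_{\rm w}=S(\tw)$, \eqref{H} now gives $S^2+S'^2\ge S_{\rm w}^2$ on the stem. As $S''(\tw)<0$, it follows that $S'\le-(S_{\rm w}^2-S^2)^{1/2}<0$ on $(\tw,\theta_T)$. Integration gives $S(\theta_T)\le S_{\rm w}\cos(\theta_T-\tw)$, and hence
\[
S_{\rm w}^{-1}\le h(1+\tw\tan\theta_T).
\]
By Lemma \ref{triple}, $\tan^2\theta_T=m_I^2/\tau^2\le p(T)\le2S_{\rm w}^{-2}$. Thus $S_{\rm w}^{-1}\le h/(1-\sqrt2\,\tw)$, and $\max p=2S_{\rm w}^{-2}-p_0\le1+C_2\tw$.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{thm2}}]
Suppose that $p_0\ge C_1\tw$. By \eqref{star} and Lemma \ref{maxp}, $p_0^2/2<w_*\le C_2\tw$. So $p_0$ and $w_*$ are as small as we wish when $c_1$ is small.

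Let $x=\tau-S_*$, which is nonnegative on $\overline\Omega$. Set $N=2400$, $\beta=w_*/8$, and
\[
H(x)=\int_0^x\frac{e^{-N\tilde x}}{\sqrt{\tilde x+\beta}}\,\dd\tilde x,\qquad
B=\frac{\sqrt{w_*}}{10}\,\frac{\cosh20(\Theta-\theta)}{\cosh20\Theta}\,H(x).
\]
We work in $\Omega'=\overline\Omega\cap\{x\le1/N\}$. This set does not meet the wall $\theta=\tw$, since $S_{\rm w}$ is close to $\sqrt2$. In $\Omega'$,
\[
xH'\le H\le2e\,xH',\qquad 2(x+\beta)H'\le H+2\sqrt\beta,\qquad \frac{H''}{H'}=-N-\frac1{2(x+\beta)} .
\]
In particular, $0<B_\tau<1$ and $2(x+\beta)B_\tau\le B+w_*/10$.

We claim that $p\le p_*+B$ in $\Omega'$. This holds on $\Gr$. On $x=1/N$, we have $B\ge c\sqrt{w_*}\ge cp_0/\sqrt2$ with an absolute constant $c$, so the claim holds there if $C_1$ is large. Suppose that $p-p_*-B$ has a positive maximum elsewhere.

\smallskip
\emph{Case 1: The maximum is interior or on $\theta=\Theta$.} At this point,
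\[
a=(\tau^2-S_*^2)+a_*+\Big(\frac1{p_*}-\frac1p\Big)\ge2\tau x-x^2+\frac9{20}w_*+\frac B{p^2}.
\]
Hence $a>x$ and $a-2(x+\beta)(\tau+B_\tau/p^2)\ge-x^2$. Therefore
\[
0=\cN p\le aB_{\tau\tau}+\tau B_\tau+\frac{B_\tau^2}{p^2}+400B\le\Big(-Na+\frac x2+800e\,x\Big)B_\tau<0,
\]
a contradiction.

\smallskip
\emph{Case 2: The maximum is on the stem.} Then $p'=S'B_\tau+B_\theta$ and $\cF p\le aB_\tau-S'B_\theta$. Let $b_1=b/(p+p_0)^2$. By \eqref{Hd} and \eqref{F}, $\cF p=-b_1p'/S'$, so that
\begin{equation}\label{stemineq}
0\le(a+b_1)B_\tau+\Big(\frac{b_1}{S'}-S'\Big)B_\theta .
\end{equation}
At this point $1<p\le1+C_2\tw$. Hence $a\le3x+C_2\tw$, and
\[
b_1=a-\frac{p_0(p-p_0)}{p(p+p_0)^2}\le a-\frac{p_0}2 .
\]
Also $|b_1|\le\frac1{10}$, and $|S'+1|\le\frac1{10}$ by \eqref{H}. Thus $b_1/S'-S'\ge\frac12$. Finally, $B_\theta\le-18B\le-18xB_\tau$. The right side of \eqref{stemineq} is therefore at most $(6x+2C_2\tw-\frac12p_0-9x)B_\tau$. This is negative if $C_1>4C_2$, again a contradiction.

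\smallskip
The claim follows. Equality holds in it at $P_*$, so $p_\tau(P_*)\le B_\tau<1$. This contradicts \eqref{star}.
\end{proof}

\section{Global Solutions of the Pressure Gradient System}\label{s5}

\begin{theorem}\label{thm3}
Under \eqref{range}, the reflection problem \eqref{pgs}--\eqref{data} with the slip boundary condition has a global bounded self-similar weak solution with the configuration of Fig.~{\rm\ref{fig}}. It equals states $(0)$ and $(1)$ outside $\Omega$, it is continuous and strictly subsonic in $\Omega$, and its pressure is that of Theorem {\rm\ref{thm1}}. The pressure increases strictly across all three shocks, including at $T$. If $p_0>0$, then $(\ln p)_t+\dv\bm u\ge0$ in distributions.
\end{theorem}

\begin{proof}
By (M3), the part of the incident shock above $T$ divides the exterior of $\Omega$ into two regions, where we place states $(0)$ and $(1)$. Let $(U_-,V_-)$ be the velocity ahead of $\Gs\cup\Gr$. For $\theta\ne\theta_T$, define in $\Omega$
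\[
U=U_-+[p]S+\int_{S(\theta)}^\tau\tilde\tau\,p_\tau(\tilde\tau,\theta)\,\dd\tilde\tau,\qquad
V=V_-+[p]S'-\int_{S(\theta)}^\tau p_\theta(\tilde\tau,\theta)\,\dd\tilde\tau .
\]
Then \eqref{rhu} and the first two equations of \eqref{ss} hold. The function $V_\theta+U-ap_\tau$ vanishes on the shocks by \eqref{F}, and its $\tau$-derivative is $-\cN p=0$. So the third equation holds too. By (M1), $V=V_-=0$ on the walls.

Since $\nabla p\in W^{1,3/2}$, the trace theorem shows that the two integrals are continuous in $\overline\Omega\setminus\{O\}$. By \eqref{tp}, so is $\bm u$. Hence the equations hold weakly across the ray $\theta=\theta_T$.

Near $O$, rescaled elliptic estimates give $r|\nabla p|+r^2|\nabla^2p|\le Cr^{2/3}$ in Cartesian coordinates. By \eqref{origin}, $\Delta p$ is bounded. Map the sector conformally onto a half-plane and reflect. The Laplacian of $p$ in the new variables lies in $L^4$, so $p$ is $C^1$ in them. This gives $|\nabla p|\le Cr^\alpha$ with $\alpha=\pi/(\Theta-\tw)-1$. For the wedge $\alpha>0$, and $r\bm u_r=\nabla p$ shows that $\bm u$ is bounded. The points $O$ and $T$ are therefore removable in the weak formulation.

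Finally, $(\ln p)_t+\dv\bm u$ vanishes off the shocks. On a shock, it is a positive multiple of $\ln\frac p{p_-}-\frac{2(p-p_-)}{p+p_-}>0$.
\end{proof}

We now turn to the Riemann problem. Take the line $\theta=\tw$ as an axis of symmetry, and fix $\theta_J\in(\tw,\frac\pi2)$. Let $\bm u_J=-\bm u_1$ for $\theta_J<\theta\le\pi+\tw$. For $\tw\le\theta<\theta_J$, let $\bm u_J$ be the constant vector parallel to the axis that has the same angular component as $-\bm u_1$ on $\theta=\theta_J$. Add $\bm u_J$ to the velocity in \eqref{data}, and reflect across the axis.

The resulting data consist of four constant states, separated by two shocks and two vortex sheets. The high pressure occupies a sector of angle $\pi+2\tw$. They have the form considered in \cite{Zheng03,CWZ}, where this angle is less than $\pi$.

\begin{theorem}
Under \eqref{range}, this Riemann problem has a global self-similar weak solution with two triple points, joined by a Mach stem and by a reflected shock, and with two straight vortex sheets. All the shocks satisfy the entropy condition. The pressure is bounded, and the velocity is bounded away from $O$ and is $O(|\ln r|)$ at $O$.
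\end{theorem}

\begin{proof}
Repeat the preceding proof with $\Theta=\pi+\tw$. Now $\alpha=0$, so $\bm u=O(|\ln r|)$, and $O$ is still removable. Add $\bm u_J$ to $\bm u$. System \eqref{pgs} is invariant under adding a constant to $\bm u$, and both $p$ and $V$ are continuous across the stationary ray $\theta=\theta_J$. Hence we again have a weak solution, with a vortex sheet on this ray. Its angular velocity vanishes on both halves of the axis, so it extends to the plane by reflection.
\end{proof}

\end{document}
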